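\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}

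\begin{document}

\title{An Onsager theorem for the compressible Euler equations with prescribed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$ and $\gamma<\frac13$. For every smooth pressure law, we show that every smooth positive density of constant mass on $[0,T]\times\T^d$ is the density of infinitely many weak solutions of the isentropic Euler equations with momentum in $C^\gamma$, the same initial data, and strictly decreasing energy. For constant density, the momentum can be taken compactly supported in time. The exponent $\frac13$ is optimal. For $\gamma<\frac14$ we obtain solutions satisfying the local energy inequality strictly. The previous exponent for this problem was $\frac17$, for both the compressible and the incompressible equations.

The iteration never changes the pressure. Consecutive generations of Mikado flows are built on Lagrangian charts with one common coordinate, and they remain disjoint while they overlap in time. A Newton step makes the stress tangent to the level sets of this coordinate wherever two generations meet.
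\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the isentropic compressible Euler equations
\begin{equation}\label{eq:Euler}
\left\{
\begin{aligned}
&\partial_t\rho+\Div m=0,\\
&\partial_tm+\Div\Big(\frac{m\otimes m}{\rho}\Big)+\nabla p(\rho)=0
\end{aligned}
\right.
\end{equation}
for a density $\rho>0$ and a momentum $m=\rho u$ on $\R\times\T^d$, where $\T^d=(\R/2\pi\Z)^d$ and $d\ge3$. The pressure law $p\in C^\infty((0,\infty))$ is fixed, and no sign is imposed on $p'$. Let $W$ be a pressure potential, that is, $\rho W'=W+p$.

\begin{df}[Weak solution]
A continuous pair $(\rho,m)$ with $\rho>0$ is a weak solution if it satisfies \eqref{eq:Euler} in the sense of distributions. Its total energy is $\int_{\T^d}\big(\frac{|m|^2}{2\rho}+W(\rho)\big)\,dx$. It satisfies the local energy inequality, and is called an entropy solution, if the distribution
$$
\cP[\rho,m]:=\partial_t\Big(\frac{|m|^2}{2\rho}+W(\rho)\Big)+\Div\Big(\Big(\frac{|m|^2}{2\rho}+W(\rho)+p(\rho)\Big)\frac m\rho\Big)
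$$
is nonpositive.
\end{df}

For the incompressible Euler equations, Onsager \cite{Ons49} identified $\frac13$ as the critical H\"older exponent for conservation of energy. Conservation above this exponent was proved by Constantin, E, and Titi \cite{CET94}. Below it, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS13} and the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS17} led to Isett's proof of the conjecture \cite{Ise18}. Buckmaster, De Lellis, Sz\'ekelyhidi, and Vicol \cite{BDSV19} prescribed the energy. Giri and Radu \cite{GR24} treated two dimensions by a Newton--Nash iteration, and Giardi and Sz\'ekelyhidi \cite{GS26} recently reached $\frac13$ for ideal magnetohydrodynamics.

Less is known under the local energy inequality. Isett \cite{Ise22} constructed such flows with H\"older exponents below $\frac1{15}$, and De Lellis and Kwon \cite{DK22} reached $\frac17$. Giri, Kwon, and Novack \cite{GKN} obtained all exponents below $\frac13$ on the $L^3$-based Besov scale by using intermittency. On the H\"older scale we know of no improvement of $\frac17$.

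For \eqref{eq:Euler}, bounded entropy solutions are not unique \cite{DS10,Chi14,CDK15}. Giri and Kwon \cite{GK22} constructed entropy solutions with smooth density and $m\in C^\gamma$ for $\gamma<\frac17$. The closest work to ours is that of Mao and Qu \cite{MQ26}. For $d=3$, and assuming $p'>0$ on $[\rho^*/2,3\rho^*/2]$, they construct a nontrivial weak solution which equals $(\rho^*,0)$ outside a bounded time interval, with $m\in C^{\gamma_m}$ and $\rho\in C^{\gamma_\rho}$ for given $\gamma_m<\frac13$ and $\gamma_\rho<\frac23$. Their density is produced by the iteration, and no energy inequality is imposed.

We show that the Onsager range for the momentum is compatible with any smooth density, any pressure law, and a prescribed energy. We also raise the exponent for entropy solutions from $\frac17$ to $\frac14$. A \emph{subsolution} is a smooth triple $(\rho,m,R)$, with $\rho>0$ and $R$ symmetric, such that
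$$
\partial_t\rho+\Div m=0,\qquad \partial_tm+\Div\Big(\frac{m\otimes m}\rho+R\Big)+\nabla p(\rho)=0.
$$
For a velocity $u$, a stress $R$, and a vector field $\phi$, called the current, put
$$
\cD(u,R,\phi):=\tfrac12\partial_t\tr R+\tfrac12\Div(u\tr R)+R:\nabla u+\Div\phi .
$$
A subsolution satisfies $\cP[\rho,m]=-u\cdot\Div R$ with $u=m/\rho$. Hence, for any smooth $\phi$,
\begin{equation}\label{eq:sub-energy}
\cP[\rho,m]+\tfrac12\partial_t\tr R+\Div\big(Ru+\tfrac12(\tr R)u+\phi\big)=\cD(u,R,\phi).
\end{equation}

\begin{thm}\label{thm:main}
Let $d\ge3$, and let $(\rho,\bar m,\bar R)$ be a subsolution on $\R\times\T^d$. Suppose that the temporal support of $\bar R$ lies in a bounded open interval $I$, and that $\bar R$ is positive definite on $J\times\T^d$ for a compact interval $J\subset I$.
\begin{enumerate}
\item[(i)] For every $0<\gamma<\frac13$ there is a weak solution $(\rho,m)$ of \eqref{eq:Euler}, with the same density $\rho$, such that $m-\bar m\in C^\gamma(\R\times\T^d)$, $m=\bar m$ for $t\notin I$, and
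\begin{equation}\label{eq:energy}
\int_{\T^d}\frac{|m|^2}\rho\,dx=\int_{\T^d}\Big(\frac{|\bar m|^2}\rho+\tr\bar R\Big)\,dx\qquad\text{for all }t\in J.
\end{equation}
\item[(ii)] If $\gamma<\frac14$ and $\varepsilon>0$, then $m$ can be chosen so that, in addition, $\cP[\rho,m]$ is a continuous function in the interior of $J\times\T^d$ and satisfies there
$$
\big|\cP[\rho,m]-\cD(\bar m/\rho,\bar R,0)\big|\le\varepsilon .
$$
\end{enumerate}
\end{thm}

\begin{co}\label{co:constant}
Let $\rho^*>0$ and $\gamma<\frac13$, and let $E$ be a smooth positive function on $[-1,1]$. There is $m\in C^\gamma(\R\times\T^d)$, supported in $(-2,2)\times\T^d$, such that $(\rho^*,m)$ is a weak solution of \eqref{eq:Euler} for every pressure law and has kinetic energy $E(t)$ for $|t|\le1$.
\end{co}

\begin{co}\label{co:density}
Let $\rho\in C^\infty([0,T]\times\T^d)$ be positive, with $\int_{\T^d}\rho\,dx$ independent of $t$. For $\gamma<\frac13$ there are infinitely many $m\in C^\gamma([0,T]\times\T^d)$, all with the same initial value, such that $(\rho,m)$ is a weak solution with strictly decreasing total energy. If $\gamma<\frac14$, they can be chosen to satisfy $\cP[\rho,m]\le-1$.
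\end{co}

Corollary~\ref{co:constant} contains \cite[Theorem~1.1]{MQ26}, with $\rho\equiv\rho^*$ and without the hypothesis on $p'$. For $\rho\equiv1$ our solutions solve the incompressible Euler equations with zero pressure. Thus Corollary~\ref{co:density} also raises the exponent for strict local dissipation in \cite{DK22} to $\frac14$.

\begin{rem}
The range in part (i) is sharp up to the endpoint. Indeed, a weak solution with $\rho,m\in C^\gamma$, $\gamma>\frac13$, and $\rho$ bounded away from zero satisfies $\cP[\rho,m]=0$ by \cite{FGSW17}. We do not claim that $\frac14$ is sharp in part (ii). Entropy solutions with $\frac14\le\gamma<\frac13$, the endpoint $\gamma=\frac13$, and the case $d=2$ are not obtained here. Nor do we construct solutions with $\cP=0$, as is done in \cite{GK22} for $\gamma<\frac17$.
\end{rem}

\subsection{Main difficulties and ideas of the proof}

\subsubsection{Gluing and the pressure}
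Mikado flows transported by a velocity $u$ can be used for a time $\tau\lesssim\|\nabla u\|_\infty^{-1}$, after which their phases must be renewed. Old and new pipes generally intersect. In \cite{Ise18,GR24} the stress is switched off while the phases are renewed, at the cost of changing the pressure. For \eqref{eq:Euler} this changes the density, as in \cite{MQ26}. The placement of pipes in \cite{DK22,GK22} leaves the pressure alone, but requires a much shorter time $\tau$.

\subsubsection{Charts with a common coordinate}
Let $\Psi$ and $\Psi'$ be transported charts with $\Psi_d=\Psi'_d$. A pipe in either chart whose direction is orthogonal to $e_d$ lies near level sets of this common coordinate. If old and new pipes are assigned different levels, they are disjoint, however much the other coordinates differ. We therefore keep one coordinate at each change of chart and renew all the others. The retained coordinate alternates, so that no coordinate is used for longer than $C\tau$.

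\subsubsection{The Newton step}
Such pipes only produce stresses tangent to the level sets. We require the stress to be tangent in a thin layer around a corrugated space--time surface separating the two charts. Outside this layer only one chart is present, and all directions are available. The force that a tangent stress cannot balance is absorbed in the time derivative of a small divergence-free correction. This correction tilts the level sets, and we account for the tilt by a finite fixed-point iteration.

The shape of the layer is borrowed from the cutoffs in \cite{BDSV19}. Absorbing a force in a time derivative is the idea of \cite{CL22,GR24}, and finite iterations of this kind go back to K\"all\'en \cite{Kal78}.

\subsubsection{Error estimates}
As in \cite{Ise22,DK22,GK22}, we carry a current, which is cancelled by the cubic moments of the pipes. Up to small powers of the frequency, the new stress and current have sizes
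$$
\delta_{q+1}^{1/2}\,\frac{\delta_q^{1/2}\lambda_q}{\lambda_{q+1}}\qquad\text{and}\qquad \delta_{q+1}\,\frac{\delta_q^{1/2}\lambda_q}{\lambda_{q+1}},
$$
where $\delta_q=\lambda_q^{-2\beta}$. Comparison with $\delta_{q+2}$ and $\delta_{q+2}^{3/2}$ gives $\beta<\frac13$ and $\beta<\frac14$, respectively. We propagate Gevrey bounds for all spatial and material derivatives. A loss of finitely many derivatives then costs only a constant, and the iterates need not be mollified.

\subsubsection*{Organization of the paper}
Section~\ref{sec:iteration} states the iterative proposition and deduces the results above. Section~\ref{sec:two-scale} contains the two-scale calculus and the perturbation identities. The Newton and Nash steps occupy Sections~\ref{sec:Newton} and~\ref{sec:Nash}, and Section~\ref{sec:closing} closes the induction. The appendices prove the Gevrey estimates and the two lemmas on Mikado flows.

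\section{The main iterative proposition}\label{sec:iteration}

\subsection{Notation and conventions}\label{sec:notation}

We write $(\nabla v)_{ij}=\partial_jv_i$, $(\Div R)_i=\partial_jR_{ij}$, and $v\odot w=v\otimes w+w\otimes v$. The operator
$$
\cR f=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-\nabla^2\Delta^{-2}\Div f
$$
produces symmetric matrix fields of zero mean, and $\Div\cR f=f-\fint f$.

Constants $C$ are independent of the stage $q$ and of the large parameter $a$ introduced below. Estimates are taken over times within distance one of $I$. A function $F$ is \emph{Gevrey} if $|\nabla^nF|\le C^{n+1}n!^2$ for all $n$. All cutoff profiles are chosen Gevrey.

Given finitely many vector fields $Z_i$, let $Z^n$ denote any composition of $n$ of them, which we call a word of length $n$. We write
$$
f=O(A)\qquad\text{if}\qquad |Z^nf|\le C^{n+1}n!^2A\quad\text{for all words and all }n\ge0.
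$$
Such an estimate holds \emph{at scales $(\lambda,\Lambda)$ along $u$} if the vector fields are
$$
Z_0=\Lambda^{-1}D_t,\quad D_t=\partial_t+u\cdot\nabla,\qquad Z_i=\lambda^{-1}\partial_i\quad(1\le i\le d).
$$
By Lemma~\ref{lem:calculus}, these estimates can be added, multiplied, differentiated, and composed with Gevrey functions. The same lemma gives three rules that we use throughout.
\begin{enumerate}
\item[(R1)] An estimate remains true when the scales are increased.
\item[(R2)] If $v=O(\Lambda/\lambda)$, then estimates at scales $(\lambda,\Lambda)$ along $u$ and along $u+v$ are equivalent.
\item[(R3)] If $u=O(1)$ and $|\nabla_{t,x}^nf|\le C^{n+1}n!^2L^nA$ with $L\le\min\{\lambda,\Lambda\}$, then $f=O(A)$.
\end{enumerate}

\subsection{Parameters and inductive assumptions}

Fix the subsolution of Theorem~\ref{thm:main}. Put $\bar u=\bar m/\rho$, $\sigma=1/\rho$, and
$$
Q(z)=\bar u\odot z+\sigma z\otimes z.
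$$
Then $m=\bar m+z$ solves \eqref{eq:Euler} and satisfies \eqref{eq:energy} if
\begin{equation}\label{eq:z}
\Div z=0,\qquad \partial_tz+\Div(Q(z)-\bar R)=0,\qquad \fint\tr(Q(z)-\bar R)\,dx=0\quad\text{on }J.
\end{equation}
Choose $c(t)\ge0$, vanishing near $J$, so that $\hat R=\bar R+c\Id$ is positive definite everywhere. Let $\chi_*(t)$ be a Gevrey cutoff supported in $I$ and equal to one near $J$ and near the temporal support of $\bar R$. Replacing $\bar R$ by $\chi_*^2\hat R=\bar R+\chi_*^2c\Id$ affects neither \eqref{eq:z} nor the conclusions of the theorem. So we assume $\bar R=\chi_*^2\hat R$.

In Case I, which gives part (i), take $\gamma<\beta<\frac13$ and $k_*=2$. In Case II, which gives part (ii), take $\gamma<\beta<\frac14$ and $k_*=3$. Choose $1<b\le2$ and $\alpha>0$ with
\begin{equation}\label{eq:alpha}
20\alpha\le(b-1)\big(1-\beta(k_*b+1)\big).
\end{equation}
For large $a$, set
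$$
\lambda_q=a^{b^q},\qquad \delta_q=\lambda_q^{-2\beta},\qquad \Lambda_q=\delta_q^{1/2}\lambda_q,\qquad \eta_q=\lambda_q^\alpha,\qquad \tau_q=\eta_q^{-4}\Lambda_q^{-1}.
$$

The data are only smooth, so we approximate them. Let $N$ be a large integer, fixed in Section~\ref{sec:two-scale}. Take a compactly supported Gevrey kernel on $\R^{1+d}$ with integral one whose moments of orders $1,\dots,N$ vanish. For $f\in\{\bar u,\sigma,\hat R\}$, let $f_q$ be the mollification of $f$ at length $\eta_q^{-1}$. Then
\begin{equation}\label{eq:data}
\begin{gathered}
|\nabla_{t,x}^nf_q|\le C^{n+1}n!^2\eta_q^{(n-1)_+},\qquad \|f_q-f\|_{C^1}\le C\eta_q^{-N},\\
|\nabla_{t,x}^n(f_{q+1}-f_q)|\le C^{n+1}n!^2\eta_{q+1}^n\eta_q^{-N}.
\end{gathered}
\end{equation}
The last bound follows from the vanishing moments when $n\le N$. When $n>N$, put $N$ derivatives on $f$ and the others on the kernels.

Put $\bar R_q=\chi_*^2\hat R_q$, and define $Q_q$ using $\bar u_q$ and $\sigma_q$. A \emph{state} is a smooth triple $(z,R,\phi)$ with $R$ symmetric, $\Div z=0$, and $\fint z\,dx=0$. At stage $q$ its \emph{velocity} is $\bar u_q+\sigma_qz$, and we set
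$$
\cM_q(z,R)=\partial_tz+\Div(Q_q(z)+R-\bar R_q),\qquad \cE_q(z,R)=\fint\tr(Q_q(z)+R-\bar R_q)\,dx.
$$
Let $(z_q,R_q,\phi_q)$ be a state with velocity $u_q$. Write $[f]_q$ for the supremum of $|Z^nf|/n!^2$ over all points and all words at scales $(\lambda_q,\Lambda_q)$ along $u_q$. We assume that the state is supported in time in a compact interval $I_q$ with $\supp\chi_*\subset I_q\subset I$, and that
\begin{gather}
\cM_q(z_q,R_q)=0,\label{ind:eq}\\
[u_q]_q\le\mathfrak M-\delta_q^{1/2},\qquad [\nabla u_q]_q\le\Lambda_q,\label{ind:u}\\
[R_q]_q\le\eta_q^{-4}\delta_{q+1},\qquad [\phi_q]_q\le\eta_q^{-1}\delta_{q+1}^{3/2}.\label{ind:R}
\end{gather}
Here $\mathfrak M\ge2$ is a constant. In Case I we take $\phi_q=0$. We abbreviate $\cE_q=\cE_q(z_q,R_q)$ and $\cD_q=\cD(u_q,R_q,\phi_q)$.

\subsection{Main iterative proposition and proof of the main theorem}

\begin{prop}\label{prop:step}
Let $\mathfrak M\ge2$, and let $a$ be sufficiently large, independently of $q$. Given a state satisfying \eqref{ind:eq}--\eqref{ind:R} at stage $q$, there is a state satisfying them at stage $q+1$, supported in the closed $16\tau_q$-neighborhood $I_{q+1}$ of $I_q$, such that
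\begin{equation}\label{eq:increment}
\|z_{q+1}-z_q\|_{C^0}+\lambda_{q+1}^{-1}\|z_{q+1}-z_q\|_{C^1_{t,x}}\le C\delta_{q+1}^{1/2}.
\end{equation}
On $J$ we have $\cE_{q+1}=\cE_q+d\,\delta_{q+1}$ and, in Case II, $|\cD_{q+1}-\cD_q|\le C\delta_{q+1}$. For fixed $I_q$, the new state at time $t$ depends only on the old state and the mollified data at times within $C\tau_q$ of $t$.
\end{prop}

\begin{prop}\label{prop:start}
There is $\mathfrak M\ge2$ such that, for large $a$, some state satisfies \eqref{ind:eq}--\eqref{ind:R} at stage $0$, with $I_0$ the convex hull of $\supp\chi_*$ and
$$
\cE_0=-d\sum_{k\ge1}\delta_k\qquad\text{on }J.
$$
In Case II, $\cD_0\to\cD(\bar u,\bar R,0)$ uniformly on $J\times\T^d$ as $a\to\infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Iterate Proposition~\ref{prop:step}, starting from Proposition~\ref{prop:start}. For large $a$, all the $I_q$ lie in a fixed compact subset of $I$. Interpolation in \eqref{eq:increment} gives $\|z_{q+1}-z_q\|_{C^\gamma}\le C\lambda_{q+1}^{\gamma-\beta}$, so $z_q\to z$ in $C^\gamma$. Moreover, $R_q\to0$ uniformly, and $\cE_q=-d\sum_{k>q}\delta_k\to0$ on $J$. Thus $z$ satisfies \eqref{eq:z}, which proves (i).

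In Case II put $R_q^*=R_q+Q_q(z_q)-Q(z_q)+\bar R-\bar R_q$ and $u_q^*=\bar u+\sigma z_q$. By \eqref{ind:eq}, the triple $(\rho,\bar m+z_q,R_q^*)$ is a subsolution. The $C^1_{t,x}$ norms of $u_q,z_q,R_q$ are at most $C\lambda_q$, so \eqref{eq:data} gives
$$
|\cD(u_q^*,R_q^*,\phi_q)-\cD_q|\le C\lambda_q^2\eta_q^{-N}\to0.
$$
On $J\times\T^d$, the functions $\cD_q$ converge uniformly to a continuous function within $C\sum_{k\ge1}\delta_k$ of $\cD_0$. Since $R_q^*\to0$ and $\phi_q\to0$ uniformly, \eqref{eq:sub-energy} identifies this limit with $\cP[\rho,m]$ in the interior. Taking $a$ large proves (ii).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{co:constant} and~\ref{co:density}]
For Corollary~\ref{co:constant}, take $\rho=\rho^*$, $\bar m=0$, and $\bar R=c(t)\Id$, where $c\in C_c^\infty((-2,2))$ equals $2E/(d|\T^d|)$ on $J=[-1,1]$.

For Corollary~\ref{co:density}, extend $\rho$ to a smooth positive function of constant mass on $\R\times\T^d$ which equals its mean $\rho^*$ for large $|t|$. Put
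$$
\bar m=-\nabla\Delta^{-1}\partial_t\rho,\qquad \bar R=-\frac{\bar m\otimes\bar m}\rho-\cR\partial_t\bar m+\big(c(t)+p(\rho^*)-p(\rho)\big)\Id,
$$
where $c\in C_c^\infty(\R)$ equals $Ae^{-Bt}$ on $J=[-1,T+1]$. This is a subsolution, and
$$
\cD(\bar u,c\Id,0)=\tfrac d2c'+\big(1+\tfrac d2\big)c\Div\bar u.
$$
Choosing first $B$ and then $A$ large gives $\bar R>0$ and $\cD(\bar u,\bar R,0)\le-3$ on $J$.

Let $c_1\ge0$ be a nonzero smooth function supported in $(T/2,T)$ and small in $C^1$. Apply the theorem with $\varepsilon=1$ to $\bar R+\varkappa c_1\Id$ for $0\le\varkappa\le1$. By \eqref{eq:energy} and \eqref{eq:sub-energy}, the total energies are strictly decreasing, and they are different for different $\varkappa$. In Case II we also have $\cP\le-1$.

The same parameters and cutoffs serve for all $\varkappa$. The initial state constructed in Section~\ref{sec:closing} depends on $\hat R_0$ locally in time. By the last assertion of Proposition~\ref{prop:step}, the solutions therefore agree for $t\le T/2-C\sum_q(\tau_q+\eta_q^{-1})$. This range includes $t=0$ when $a$ is large.
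\end{proof}

\section{Two-scale fields and perturbation identities}\label{sec:two-scale}

Fix $q$, and drop this index from $\eta_q,\sigma_q,\cM_q$, and the functional $\cE_q$. A term is \emph{negligible} if it is $O(\lambda_{q+1}^C\eta^{-N})$, with an exponent $C$ independent of $N$. Derivatives of negligible terms are negligible. Only finitely many such exponents occur below. We fix $N$ so that $\lambda_{q+1}^C\eta^{-N}\le\lambda_{q+1}^{-5}$ for all of them.

\subsection{Two-scale fields}

Work at scales $(\lambda',\Lambda')$ along $u$. A \emph{chart} is a time-dependent map $\Psi:\T^d\to\T^d$ with $D_t\Psi=0$ and $(\nabla\Psi)^{\pm1}=O(1)$. Fix a chart and an integer $\kappa\ge\eta\lambda'$.

A \emph{two-scale field} is a function $f(t,x,y)$ with $y\in\T^d$. It is estimated with the vector fields $Z_0,\dots,Z_d,\partial_{y_1},\dots,\partial_{y_d}$, and it represents the function $f(t,x,\kappa\Psi(t,x))$. Thus $D_t$ acts only on $(t,x)$, while $\partial_i$ stands for $\partial_{x_i}+\kappa\,\partial_i\Psi\cdot\nabla_y$. We write $\Div_x$ for the part of $\Div$ acting on $x$ alone. If $f=O(A)$, then the represented function is $O(A)$ at scales $(\kappa,\Lambda')$, by Lemma~\ref{lem:calculus}(c).

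Let $\langle f\rangle$ be the average in $y$, and call $f$ \emph{mean-free} if $\langle f\rangle=0$. This property is preserved by differentiation and by multiplication with fields independent of $y$. The next lemma is the usual repeated integration by parts; compare \cite{BMNV21}.

\begin{lem}\label{lem:inverse}
Let $f=O(A)$ be a mean-free two-scale vector field. There is a mean-free symmetric matrix field $T=O(A/\kappa)$ with $f-\Div T=O(A\eta^{-N})$. The same holds for scalar $f$, with $T$ a vector field. The support in $(t,x)$ is not enlarged, and if $f$ depends on $y$ only through $y_1$, so does $T$.
\end{lem}

\begin{proof}
Let $M=(\nabla\Psi)^{-1}$. Put $T_1=\kappa^{-1}M\,\cR_y(\nabla\Psi f)\,M^T$ in the vector case and $T_1=\kappa^{-1}M\nabla_y\Delta_y^{-1}f$ in the scalar case. The operators in $y$ are bounded on $L^\infty$ and commute with all the vector fields, so $T_1=O(A/\kappa)$. The remainder $f-\Div T_1=-\Div_xT_1$ is mean-free and $O(A/\eta)$. Repeat this $N$ times.
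\end{proof}

\subsection{Perturbation identities}

Let $(z,R,\phi)$ and $(z+w,R',\phi')$ be states with velocities $u$ and $u+\sigma w$. Denote the corresponding values of the three functionals by $\cM,\cE,\cD$ and $\cM',\cE',\cD'$. Put
\begin{gather*}
H=\sigma w\otimes w+R'-R,\qquad \cL w=D_tw+(\Div u)w+(w\cdot\nabla)u,\\
\Theta=\tfrac12(D_t+\Div u)\tr H+H:\nabla u-\sigma w\cdot\Div R,\qquad
\Xi=\tfrac12\sigma^2|w|^2w+\sigma R'w+\tfrac12\sigma(\tr R')w.
\end{gather*}

\begin{lem}\label{lem:identities}
With $r=\cL w+\Div H$, we have
\begin{gather*}
\cM'-\cM=r,\qquad \cE'-\cE=\fint(2u\cdot w+\tr H)\,dx,\\
\cD'-\cD=\Theta+\Div(\phi'-\phi+\Xi)+\tfrac12\mathfrak e|w|^2-\sigma w\cdot r,
\end{gather*}
where $\mathfrak e=\sigma\Div u-D_t\sigma$ satisfies $|\mathfrak e|\le C\eta^{-N}$.
\end{lem}

\begin{proof}
The first two identities follow from $Q_q(z+w)-Q_q(z)=u\odot w+\sigma w\otimes w$. Since $\Div w=0$,
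$$
\sigma w\cdot r=(D_t+\Div u)\frac{\sigma|w|^2}2+\sigma w\otimes w:\nabla u+\tfrac12\mathfrak e|w|^2+\Div\big(\tfrac12\sigma^2|w|^2w\big)+\sigma w\cdot\Div(R'-R).
$$
On the other hand,
$$
\cD'=\tfrac12(D_t+\Div u)\tr R'+R':\nabla u+\Div\big(\sigma R'w+\tfrac12\sigma(\tr R')w+\phi'\big)-\sigma w\cdot\Div R'.
$$
Eliminating $\sigma w\cdot\Div R'$ gives the third identity. Finally, $\Div z=0$ implies
$$
\mathfrak e=\sigma_q\Div\bar u_q-\partial_t\sigma_q-\bar u_q\cdot\nabla\sigma_q.
$$
This expression vanishes for the unmollified data by the continuity equation, so the bound follows from \eqref{eq:data}.
\end{proof}

We call the two states \emph{equivalent} if $\cM'-\cM$ is negligible, $\cE'-\cE$ is the spatial mean of a negligible function, and $\sup|\cD'-\cD|\le C\lambda_{q+1}^C\eta^{-N}$. Suppose that $w$ and $H$ are sums of mean-free two-scale fields, boundedly many at each time. Then the condition on $\cE$ holds by Lemma~\ref{lem:inverse}. In this situation the states are equivalent as soon as
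\begin{equation}\label{eq:criterion}
\cL w+\Div H\quad\text{and}\quad\Theta+\Div(\phi'-\phi+\Xi)\quad\text{are negligible.}
\end{equation}
Negligible changes of $R'$ and $\phi'$ preserve equivalence.

\section{The Newton step}\label{sec:Newton}

\subsection{Parameters and cutoffs}

Let $(z_q,R_q,\phi_q)$ satisfy the inductive assumptions. Write $u=u_q$, $\delta=\delta_{q+1}$, $\tau=\tau_q$, and
$$
\nu=\tau\Lambda_q=\eta^{-4},\qquad \mu=\lceil\eta\Lambda_q\delta^{-1/2}\rceil .
$$
Then
\begin{equation}\label{eq:mu}
\mu\ge\eta\lambda_q,\qquad \tau\mu\delta^{1/2}\le2\eta^{-3}.
\end{equation}
By \eqref{eq:data} and (R3), the fields $\bar u_q$, $\sigma^{\pm1/2}$, and $z_q$ are $O(1)$ at scales $(\lambda_q,\Lambda_q)$ along $u$.

Put $t_k=10k\tau$. The \emph{$k$-th window} is the time interval $|s|\le4$, where $s=(t-t_k)/\tau$. Let $[t_{k_-},t_{k_+}]$ be the smallest interval of this form containing $I_q$, and call the windows with $k_-\le k\le k_+$ \emph{active}. Let $\chi(t)$ be a cutoff at scale $\tau$ which equals one within distance $5\tau$ of $[t_{k_-},t_{k_+}]$ and is supported within distance less than $6\tau$ of it. Set
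$$
R=\delta\chi^2\Id+R_q.
$$
Thus $R=\delta\Id+O(\delta\nu)$ in the active windows.

Let $j_k=d$ for even $k$ and $j_k=1$ for odd $k$. We describe the construction in an even active window. In an odd window the indices $1$ and $d$ are exchanged.

For $l=2,3$, let $\chi_l(s)\in[0,1]$ equal one for $|s|\le l$ and be supported in $|s|<l+1$. Let $h:\R\to[0,1]$ be a Gevrey function with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$. For a small absolute constant $\varepsilon_0$, put $\vartheta=(s-\cos y_1)/\varepsilon_0$ and
$$
\zeta_\pm=c(s)\,h(\pm\vartheta-1),\qquad \omega=\zeta_-^2+\zeta_+^2,\qquad \pi_-=\cos\big(\tfrac\pi2h(\vartheta)\big),\qquad \pi_+=\sin\big(\tfrac\pi2h(\vartheta)\big).
$$
The factor $c(s)>0$ is determined by $\langle\omega\rangle=1$. For each $s$, the set $\{y_1:|\vartheta|<2\}$ has measure at most $C\varepsilon_0^{1/2}$. Hence, for small $\varepsilon_0$, these functions are Gevrey and
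\begin{equation}\label{eq:cutoffs}
0\le\omega\le\tfrac32,\qquad \zeta_-\zeta_+=\zeta_-\pi_+=\zeta_+\pi_-=0,\qquad \zeta_\pm=1\quad\text{for }\pm s\ge2.
\end{equation}
In particular $\omega=1$ for $|s|\ge2$, and $\omega^{3/2}=\zeta_-^3+\zeta_+^3$.

Let $\Phi$ solve $D_t\Phi=0$ with $\Phi=\mathrm{id}$ at $s=-4$, and put $Y_i=(\nabla\Phi)^{-1}e_i$. By Lemma~\ref{lem:transport}, at scales $(\lambda_q,\tau^{-1})$ along $u$,
$$
(\nabla\Phi)^{\pm1}=\Id+O(\nu),\qquad D_tY_i=(Y_i\cdot\nabla)u=O(\nu/\tau).
$$
In this section, two-scale fields refer to these scales, the chart $\Phi$, and the frequency $\kappa=\mu$. They depend on $y$ only through $y_1$. The symbol $\partial_{y_1}^{-1}$ denotes the mean-free primitive.

\subsection{The linear correction}

\begin{lem}\label{lem:linear}
Let $f=O(\mu B)$, $B\le1$, be a mean-free vector field supported in $|s|<4$. There are mean-free fields $v=O(\tau\mu B)$ and $T=O(B)$, linear in $f$ and supported in $|s|<4$, with the following properties. The field $v$ is the divergence of an antisymmetric matrix, $T$ is symmetric,
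$$
T\nabla\Phi_d=0\quad\text{for }|s|\le3,
$$
and $\cL v+\Div T+f$ is negligible.
\end{lem}

\begin{proof}
Write $f=\sum_if^iY_i$ and put $F^i=\mu^{-1}\partial_{y_1}^{-1}f^i=O(B)$. Let $G$ solve $D_tG=-F^d$ with $G=0$ at $s=-4$. It is mean-free, and $G=O(\tau B)$ by Lemma~\ref{lem:transport}. Set
\begin{align*}
v_1&=\Div\big(\chi_3G\,(Y_d\otimes Y_1-Y_1\otimes Y_d)\big),\\
T_1&=-F^1Y_1\otimes Y_1-\sum_{1<i<d}F^i\,Y_i\odot Y_1-\big((1-\chi_3)F^d+G\,\partial_t\chi_3\big)Y_d\odot Y_1.
\end{align*}
We have $Y_i\cdot\nabla\Phi_j=\delta_{ij}$, and the last term of $T_1$ vanishes for $|s|\le3$. Hence $T_1\nabla\Phi_d=0$ there. Moreover $v_1=\mu\chi_3\,\partial_{y_1}G\,Y_d+O(\tau\lambda_qB)$. Using $\lambda_q\le\mu/\eta$ and $\nu\le1/\eta$, we find
\begin{align*}
\cL v_1&=\big(-\chi_3f^d+\mu\,\partial_t\chi_3\,\partial_{y_1}G\big)Y_d+O(\mu B/\eta),\\
\Div T_1&=-\sum_{i<d}f^iY_i-\big((1-\chi_3)f^d+\mu\,\partial_t\chi_3\,\partial_{y_1}G\big)Y_d+O(\mu B/\eta).
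\end{align*}
Thus $\cL v_1+\Div T_1+f=O(\mu B/\eta)$. This remainder is mean-free and supported in $|s|<4$. Repeat the construction $N$ times and add the results.
\end{proof}

\subsection{The nonlinear correction}

For a vector $n$ close to $e_d$, put
$$
\Sym_n(V)=|n|^{-2}V\odot n-|n|^{-4}(V\cdot n)\,n\otimes n.
$$
This matrix is symmetric and satisfies $\Sym_n(V)n=V$ and $\Sym_{e_d}(e_d)=e_d\otimes e_d$. The leading change of the stress is
$$
H^0=\delta(\omega-1)(e_d\otimes e_d-e_2\otimes e_2).
$$
It is mean-free, trace-free, and supported in $|s|\le2$. Since $\partial_2\Phi_1$ and $\partial_d\Phi_1$ are $O(\nu)$,
\begin{equation}\label{eq:H0}
\Div H^0=O(\mu\delta\nu),\qquad \delta\Id+H^0=\delta\diag(1,2-\omega,1,\dots,1,\omega).
\end{equation}

\begin{lem}\label{lem:nonlinear}
There are two-scale fields $v,H,g,V_0$ with the following properties.
\begin{enumerate}
\item[(a)] The fields $v$ and $H$ are mean-free and supported in $|s|<4$, the matrix $H$ is symmetric, and $v$ is the divergence of an antisymmetric matrix. Moreover $v=O(\eta^{-7}\delta^{1/2})$, $H=H^0+O(\delta\nu)$, and $\cL v+\Div H$ is negligible.
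\item[(b)] The scalar $g$ vanishes at $s=-4$, $\nabla g=O(\nu)$, and $(D_t+\sigma v\cdot\nabla)(\Phi_d+g)$ is negligible.
\item[(c)] We have $V_0=\delta e_d+O(\delta\nu)$. With $S=R+H-\sigma v\otimes v$, the field $S\nabla(\Phi_d+g)-\omega V_0$ is negligible for $|s|\le3$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider pairs $(X,g)$, where $X$ is a vector field supported in $|s|<4$ and $g$ is a scalar vanishing at $s=-4$. Say that a pair has \emph{size} $B$ if $X=O(\delta B)$ and $g=O(\mu^{-1}\eta^{-3}B)$.

Given a pair of size $\nu$, define the mean-free matrix
$$
K=H^0+\Sym_{\nabla\Phi_d}\big(X-\omega\langle X\rangle\big).
$$
By \eqref{eq:H0}, $\Div K=O(\mu\delta\nu)$. Let $v,T$ be given by Lemma~\ref{lem:linear} for $f=\Div K$, and put $H=K+T$. Then (a) holds by \eqref{eq:mu}. Put $S=R+H-\sigma v\otimes v$ and
$$
\mathcal N=(R+H^0)\nabla\Phi_d-\delta\omega e_d-\sigma(v\cdot\nabla\Phi_d)v+S\nabla g.
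$$
For $|s|\le3$ we have $T\nabla\Phi_d=0$, and therefore
\begin{equation}\label{eq:normal}
S\nabla(\Phi_d+g)=\omega\big(\delta e_d-\langle X\rangle\big)+X+\mathcal N.
\end{equation}
Define a new pair $(X',g')$ by
$$
X'=-\chi_3\mathcal N,\qquad D_tg'=-\sigma v\cdot\nabla(\Phi_d+g),\qquad g'=0\quad\text{at }s=-4.
$$
By \eqref{eq:H0}, $\mathcal N=O(\delta\nu)$. By Lemma~\ref{lem:transport} and \eqref{eq:mu}, $g'=O(\tau\eta^{-7}\delta^{1/2})=O(\mu^{-1}\eta^{-6}\nu)$. So the new pair also has size $\nu$.

Suppose that two pairs of size $\nu$ differ by a pair of size $B\le\nu$, and denote differences by a dot. Since Lemma~\ref{lem:linear} is linear,
$$
\dot v=O(\eta^{-3}\delta^{1/2}B),\qquad \dot S=O(\delta B),\qquad \nabla\dot g=O(\eta^{-3}B).
$$
Using also $S=O(\delta)$ and $\nabla g=O(\eta^{-3}\nu)$, we obtain
$$
\dot{\mathcal N}=O(\eta^{-3}\delta B),\qquad \dot g'=O(\tau\eta^{-3}\delta^{1/2}B)=O(\mu^{-1}\eta^{-6}B).
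$$
Hence the images differ by a pair of size $\eta^{-3}B$.

Start from $(0,0)$ and iterate $N$ times. The resulting pair $(X,g)$ has size $\nu$ and differs from its image by a negligible pair. Now (b) follows from
$$
(D_t+\sigma v\cdot\nabla)(\Phi_d+g)=D_t(g-g').
$$
For $|s|\le3$ we have $X+\mathcal N=X-X'$. So (c) follows from \eqref{eq:normal}, with $V_0=\delta e_d-\langle X\rangle$.
\end{proof}

\subsection{The current and the corrected state}

\begin{prop}\label{prop:Newton}
There is a state $(z_q+v,S,\tilde\phi)$, equivalent to $(z_q,R,\phi_q)$ and equal to it outside the active windows, with the following properties at scales $(\mu,\tau^{-1})$ along its velocity $\tilde u=u+\sigma v$. First,
$$
v=O(\delta^{1/2}),\qquad \nabla\tilde u=O(\Lambda_q),\qquad \tilde\phi=O(\delta^{3/2}/\eta).
$$
Second, let $\Phi^k$ be transported by $\tilde u$ and equal to the identity at time $t_k-4\tau$. Then $(\nabla\Phi^k)^{\pm1}=\Id+O(\nu)$ for $|t-t_k|\le20\tau$. Third, in an even active window, with $\bn=\nabla\Phi^k_d$,
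\begin{equation}\label{eq:structure}
S=\delta\diag(1,2-\omega,1,\dots,1,\omega)+O(\delta\nu),\qquad S\bn=\omega V,\qquad \tilde\phi\cdot\bn=\omega^{3/2}V',
\end{equation}
where $V=\delta e_d+O(\delta\nu)$ and $V'=O(\delta^{3/2}/\eta)$. Here the cutoffs are evaluated at $y_1=\mu\Phi_1$. The same holds in odd active windows, with $1$ and $d$ exchanged.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:nonlinear} in each active window, and write $n=\nabla(\Phi_d+g)=e_d+O(\nu)$.

\emph{The current.} Form $\Theta$ and $\Xi$ with $w=v$ and $R'=S$. Since $H^0$ is trace-free, $\tr H=O(\delta\nu)$. Also $\Div R=O(\delta\lambda_q)$. Hence $\Theta$ is mean-free and $O(\delta\Lambda_q)$. By Lemma~\ref{lem:inverse}, it equals $\Div U$ up to a negligible term, with
$$
U=O(\delta\Lambda_q/\mu)=O(\delta^{3/2}/\eta).
$$
The field $\phi^0=\phi_q-U-\Xi$ is $O(\delta^{3/2}/\eta)$, and \eqref{eq:criterion} holds with $\phi'=\phi^0$.

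We adjust the normal component of $\phi^0$ by divergence-free fields. Given a scalar $f=O(B)$, write $f=c\,\omega^{3/2}+f_0$, where $c=\langle f\rangle/\langle\omega^{3/2}\rangle$. Then $f_0$ is mean-free, and $c=O(B)$ because $\langle\omega^{3/2}\rangle\ge1$. The field
$$
\phi^{\rm c}=\mu^{-1}\Div\big(\chi_3\,\partial_{y_1}^{-1}f_0\,(Y_d\otimes Y_1-Y_1\otimes Y_d)\big)=\chi_3f_0Y_d+O(B/\eta)
$$
is divergence-free. The function $f_1=\chi_3f_0-\phi^{\rm c}\cdot n$ is $O(B/\eta)$, and
$$
f-\phi^{\rm c}\cdot n=c\,\omega^{3/2}+f_1\qquad\text{for }|s|\le3.
$$
Start with $f=\phi^0\cdot n$, continue with $f_1$, and repeat $N$ times. Subtract all the fields $\phi^{\rm c}$ from $\phi^0$. We obtain $\tilde\phi$ and $V_0'$, both $O(\delta^{3/2}/\eta)$, such that $\tilde\phi\cdot n-\omega^{3/2}V_0'$ is negligible for $|s|\le3$. The criterion \eqref{eq:criterion} still holds.

\emph{The exact normal.} Now evaluate all two-scale fields. By \eqref{eq:mu}, $\sigma v=O(1/(\tau\mu))$, so estimates at scales $(\mu,\tau^{-1})$ along $u$ and $\tilde u$ are equivalent. Also $\nabla(\sigma v)=O(\mu\eta^{-7}\delta^{1/2})=O(\Lambda_q)$. Lemma~\ref{lem:transport} gives the bound for $\nabla\Phi^k$. Together with Lemma~\ref{lem:nonlinear}(b), it shows that $\Phi_d^k-\Phi_d-g$ is negligible in the window. So $\bn-n$ is negligible, and therefore so are
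$$
r=\chi_2(S\bn-\omega V_0),\qquad r'=\chi_2(\tilde\phi\cdot\bn-\omega^{3/2}V_0').
$$
Put
$$
V=V_0+(1-\chi_2)(S\bn-\omega V_0),\qquad V'=V_0'+(1-\chi_2)(\tilde\phi\cdot\bn-\omega^{3/2}V_0').
$$
These fields satisfy the stated bounds. Since $\omega=1$ on the support of $1-\chi_2$, we have $S\bn=\omega V+r$ and $\tilde\phi\cdot\bn=\omega^{3/2}V'+r'$ throughout the window. Finally, subtract the negligible fields $\Sym_\bn(r)$ from $S$ and $r'\bn/|\bn|^2$ from $\tilde\phi$.
\end{proof}

\section{The Nash step}\label{sec:Nash}

\subsection{The perturbation and the new errors}

This subsection is used twice, and its parameters $\delta,\mu,\tau$ need not be those of Section~\ref{sec:Newton}.

\begin{df}\label{df:Mikado}
A state $(z,S,\phi)$ with velocity $u$ has a \emph{Mikado representation} of size $\delta$ at scales $(\mu,\tau^{-1})$ if
$$
S=\sigma\sum_ia_i^2\,\hat\xi_i\otimes\hat\xi_i,\qquad \phi=\tfrac12\sigma^2\sum_ic_ia_i^3|\hat\xi_i|^2\hat\xi_i,\qquad \hat\xi_i=(\nabla\Psi_i)^{-1}\xi_i,
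$$
and the following conditions hold at these scales along $u$.
\begin{enumerate}
\item[(a)] The amplitudes satisfy $a_i=O(\delta^{1/2})$, and boundedly many are nonzero near each time.
\item[(b)] Each $\Psi_i$ is a chart near the temporal support of $a_i$.
\item[(c)] The triples $(\xi_i,c_i,\psi_i)$ belong to a fixed finite list as in Lemma~\ref{lem:pipes}.
\item[(d)] For every integer $\lambda$, the product of any two of the functions $a_i\psi_i(\lambda\Psi_i)$ vanishes.
\end{enumerate}
\end{df}

\begin{prop}\label{prop:Nash}
Suppose that $(z,S,\phi)$ has such a representation, that $u,\sigma=O(1)$, and that $\nabla u=O(\tau^{-1})$. Assume $\delta\le1\le\mu$, and let $\lambda\le\lambda_{q+1}$ be an integer with
\begin{equation}\label{eq:Nash-scales}
\delta^{1/2}\mu\le\tau^{-1}\le\delta^{1/2}\lambda,\qquad \eta\mu\le\lambda.
\end{equation}
Then there is an equivalent state $(z+w,R',\phi')$ such that, at scales $(\lambda,\tau^{-1})$ along $u$,
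$$
w=O(\delta^{1/2}),\qquad R'=O\Big(\frac{\delta^{1/2}}{\tau\lambda}\Big),\qquad \phi'=O\Big(\frac\delta{\tau\lambda}\Big).
$$
These fields and the negligible errors are supported in time in the union of the temporal supports of the $a_i$.
\end{prop}

\begin{proof}
For each $i$ we use two-scale fields with chart $\Psi_i$ and frequency $\kappa=\lambda$. They are evaluated before we sum over $i$. Put $M_i=(\nabla\Psi_i)^{-1}$ and
$$
\Omega_i=\xi_i\otimes\nabla_y\Delta_y^{-1}\psi_i-\nabla_y\Delta_y^{-1}\psi_i\otimes\xi_i.
$$
This matrix is antisymmetric and mean-free, and $\Div_y\Omega_i=\psi_i\xi_i$. Define
$$
w_i=\lambda^{-1}\Div(a_iM_i\Omega_iM_i^T)=a_i\psi_i\hat\xi_i+O(\delta^{1/2}\mu/\lambda),\qquad w=\sum_iw_i,\qquad w^{\rm p}=\sum_ia_i\psi_i\hat\xi_i.
$$
Then $w$ is divergence-free and has zero spatial mean. By Definition~\ref{df:Mikado}(d),
$$
\sigma w^{\rm p}\otimes w^{\rm p}=S+\sum_iG_i,\qquad \tfrac12\sigma^2|w^{\rm p}|^2w^{\rm p}=\phi+\sum_ig_i,
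$$
with the mean-free fields
$$
G_i=\sigma a_i^2(\psi_i^2-1)\,\hat\xi_i\otimes\hat\xi_i,\qquad g_i=\tfrac12\sigma^2a_i^3(\psi_i^3-c_i)|\hat\xi_i|^2\hat\xi_i.
$$
Since $\xi_i\cdot\nabla_y\psi_i=0$, their divergences involve only derivatives in $x$. Hence $\Div G_i=O(\delta\mu)$ and $\Div g_i=O(\delta^{3/2}\mu)$.

\emph{The stress.} By \eqref{eq:Nash-scales}, the mean-free field $\cL w_i+\Div G_i$ is $O(\delta^{1/2}/\tau)$. Lemma~\ref{lem:inverse} gives a mean-free symmetric $T_i=O(\delta^{1/2}/(\tau\lambda))$ such that $\cL w_i+\Div(G_i+T_i)$ is negligible. Put $H_i=G_i+T_i=O(\delta)$ and
$$
R'=\sum_iT_i-\sigma(w\otimes w-w^{\rm p}\otimes w^{\rm p}).
$$
Then $H=\sum_iH_i$. The last term of $R'$ is $O(\delta\mu/\lambda)$, so $R'$ has the required size.

\emph{The current.} The expression $\Theta$ is linear in $(w,H)$. Thus $\Theta=\sum_i\Theta_i$, where
$$
\Theta_i=\tfrac12(D_t+\Div u)\tr H_i+H_i:\nabla u-\sigma w_i\cdot\Div S.
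$$
Since $\Div S=O(\delta\mu)$, the field $\Theta_i+\Div g_i$ is mean-free and $O(\delta/\tau)$. By Lemma~\ref{lem:inverse}, it equals $\Div U_i$ up to a negligible term, with $U_i=O(\delta/(\tau\lambda))$. Put
$$
\phi'=-\sum_iU_i-\tfrac12\sigma^2\big(|w|^2w-|w^{\rm p}|^2w^{\rm p}\big)-\sigma R'w-\tfrac12\sigma(\tr R')w.
$$
Every term is $O(\delta/(\tau\lambda))$, and $\phi'-\phi+\Xi=\sum_i(g_i-U_i)$. So \eqref{eq:criterion} holds.
\end{proof}

\subsection{Charts and amplitudes}

We return to the notation of Section~\ref{sec:Newton}.

\begin{prop}\label{prop:representation}
The state $(z_q+v,S,\tilde\phi)$ of Proposition~\ref{prop:Newton} has a Mikado representation of size $\delta$ at scales $(\mu,\tau^{-1})$, with amplitudes supported in $\supp\chi$.
\end{prop}

\begin{proof}
\emph{Step 1: the charts.} For $t_k-4\tau\le t\le t_{k+1}+4\tau$, define
$$
\Psi^k_j=\begin{cases}\Phi_j^{k+1},&j=j_{k+1},\\ \Phi_j^k,&j\ne j_{k+1}.\end{cases}
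$$
Each coordinate is transported by $\tilde u$, and $\nabla\Psi^k=\Id+O(\nu)$. So $\Psi^k$ is a chart. Since $j_k\ne j_{k+1}$,
\begin{equation}\label{eq:common}
\Psi^{k-1}_{j_k}=\Phi^k_{j_k}=\Psi^k_{j_k}\qquad\text{in the $k$-th window.}
\end{equation}

\emph{Step 2: splitting the stress and the current.} In an active window, put
\begin{gather*}
F=\Sym_\bn(V)+\frac\delta{10}\Big(\Id-\frac{\bn\otimes\bn}{|\bn|^2}\Big),\qquad P=S-\omega F,\\
\phi^F=\frac{V'\bn}{|\bn|^2},\qquad \phi^P=\tilde\phi-\omega^{3/2}\phi^F.
\end{gather*}
By \eqref{eq:structure}, $P\bn=0$ and $\phi^P\cdot\bn=0$. In an even window, up to errors $O(\nu)$,
$$
\frac F\delta=\diag\big(\tfrac1{10},\dots,\tfrac1{10},1\big),\qquad \frac P\delta=\diag\big(1-\tfrac\omega{10},\,2-\tfrac{11\omega}{10},\,1-\tfrac\omega{10},\dots,1-\tfrac\omega{10},\,0\big).
$$
The first $d-1$ diagonal entries of the second matrix lie in $[\frac13,2]$, because $\omega\le\frac32$. Define
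$$
\hat F=F+(1-\chi_2^2)P,\qquad \hat\phi^F=\phi^F+(1-\chi_2^3)\phi^P,\qquad \hat\phi^P=\frac{\phi^P}{\pi_-^3+\pi_+^3}.
$$
Since $\omega=1$ wherever $\chi_2\ne1$,
\begin{equation}\label{eq:split}
S=\sum_\pm\big((\chi_2\pi_\pm)^2P+\zeta_\pm^2\hat F\big),\qquad \tilde\phi=\sum_\pm\big((\chi_2\pi_\pm)^3\hat\phi^P+\zeta_\pm^3\hat\phi^F\big).
\end{equation}
For $3\le|s|\le4$ we have $\hat F=S$ and $\hat\phi^F=\tilde\phi$. These two fields therefore extend smoothly outside the active windows as $\delta\Id+R_q$ and $\phi_q$.

Let $\theta_k$ equal $\zeta_+$ in the $k$-th window, $\chi$ between this window and the next, and $\zeta_-$ in the next window. Set $\theta_k=0$ at all other times and in inactive windows. This function is smooth. We consider the following \emph{pieces} $(\theta,A,\mathsf a,\Psi)$:
$$
(\chi_2\pi_-,P,\hat\phi^P,\Psi^{k-1}),\qquad (\chi_2\pi_+,P,\hat\phi^P,\Psi^k),\qquad (\theta_k,\hat F,\hat\phi^F,\Psi^k).
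$$
The first two are taken in each active window $k$ and are called \emph{tangent}. The third is taken for $k_--1\le k\le k_+$ and is called \emph{full}. By \eqref{eq:split}, and since $R_q$ and $\phi_q$ vanish where $\chi\ne1$, summing over all pieces gives
$$
S=\sum\theta^2A,\qquad \tilde\phi=\sum\theta^3\mathsf a.
$$

\emph{Step 3: the amplitudes.} For each piece put
$$
\check A=\delta^{-1}\nabla\Psi\,A\,\nabla\Psi^T,\qquad \check{\mathsf a}_j=\frac{2(\nabla\Psi\,\mathsf a)_j}{\sigma^{1/2}\delta^{3/2}|(\nabla\Psi)^{-1}e_j|^2}.
$$
Then $\check A=O(1)$ and $\check{\mathsf a}=O(1/\eta)$. For a full piece, the eigenvalues of $\check A$ lie in $[\frac1{20},3]$. For a tangent piece, \eqref{eq:common} shows that the $j_k$-th row and column of $\check A$ vanish, as does $\check{\mathsf a}_{j_k}$. The remaining block of $\check A$ has eigenvalues in $[\frac1{20},3]$.

Apply Lemma~\ref{lem:geometric} in dimension $d$ for full pieces, and in the coordinate hyperplane $e_{j_k}^\perp$ for tangent pieces. Put
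$$
a_i=\theta\,(\delta/\sigma)^{1/2}\,\Gamma_i(\check A,\check{\mathsf a})=O(\delta^{1/2}).
$$
The two sums in Definition~\ref{df:Mikado}, taken over this piece, equal $\theta^2A$ and $\theta^3\mathsf a$. For the second sum we use that $c_i\ne0$ only for coordinate directions.

\emph{Step 4: disjointness.} There are five types of pieces: the full ones, and the tangent ones distinguished by their sign and by the parity of $k$. Give each type its own copy of its list of directions. Choose profiles for the union of these five lists by Lemma~\ref{lem:pipes}.

Pieces with the same chart have different types. So two distinct pipes with the same chart have profiles with disjoint supports. Suppose instead that two pipes have different charts and that their amplitudes are nonzero at a common point. By \eqref{eq:cutoffs}, they belong to the two tangent pieces of one window $k$. Both directions are then orthogonal to $e_{j_k}$, so the supports of the two profiles have disjoint projections to the $j_k$-th coordinate. By \eqref{eq:common}, this coordinate takes the same value $\lambda\Phi^k_{j_k}$ for both pipes. Hence one of the two profiles vanishes at that point. This proves condition (d).
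\end{proof}

\section{Proof of the main iterative proposition}\label{sec:closing}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put $\lambda=\lceil\lambda_{q+1}/\eta\rceil$. By \eqref{eq:alpha}, $\eta^5\Lambda_q\le\Lambda_{q+1}$, that is, $\tau^{-1}\le\delta^{1/2}\lambda_{q+1}/\eta$. Together with \eqref{eq:mu}, this gives \eqref{eq:Nash-scales}. Propositions~\ref{prop:Newton}, \ref{prop:representation}, and~\ref{prop:Nash} produce a state $(z_{q+1},R',\phi')$, with $z_{q+1}=z_q+v+w$, which is equivalent to $(z_q,R,\phi_q)$.

From now on we work at scales $(\lambda,\delta^{1/2}\lambda)$. By \eqref{eq:data} and (R3), the differences between the data at stages $q$ and $q+1$ are negligible. Also $v,w=O(\delta^{1/2})$. By (R1) and (R2), all the estimates obtained so far hold at these scales along $u_{q+1}=\bar u_{q+1}+\sigma_{q+1}z_{q+1}$. In particular,
\begin{equation}\label{eq:new-u}
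u_{q+1}=O(1),\qquad u_{q+1}-u_q=O(\delta^{1/2}),\qquad \nabla u_{q+1}=O(\delta^{1/2}\lambda).
\end{equation}
Since $\partial_t=D_t-u_{q+1}\cdot\nabla$, the bounds on $v$ and $w$ give \eqref{eq:increment}.

We next change the data and remove the negligible errors. The stress
$$
R''=R'+Q_q(z_{q+1})-Q_{q+1}(z_{q+1})+\bar R_{q+1}-\bar R_q
$$
differs from $R'$ by a negligible term. Since $\cM_q(z_q,R)=0$, equivalence gives
$$
\cM_{q+1}(z_{q+1},R'')=r,\qquad \cE_{q+1}(z_{q+1},R'')=\cE_q(z_q,R_q)+d\,\delta\chi^2+\fint r'\,dx,
$$
with $r$ and $r'$ negligible and supported in $\supp\chi$. The field $r$ has zero spatial mean, because $z_{q+1}$ does. Define
\begin{equation}\label{eq:final}
R_{q+1}=R''-\cR r-\frac1d\Big(\fint r'\,dx\Big)\Id.
\end{equation}
Put $\phi_{q+1}=\phi'$ in Case II and $\phi_{q+1}=0$ in Case I. Then \eqref{ind:eq} holds at stage $q+1$, and $\cE_{q+1}=\cE_q+d\,\delta$ on $J$. By Lemma~\ref{lem:nonlocal}, $R_{q+1}-R'$ is negligible. The new state is supported in $\supp\chi\subset I_{q+1}$.

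In Case II, on $J$, the only change in $\cD$ that is not negligible comes from replacing $R_q$ by $R$. It equals $(1+\frac d2)\delta\Div u_q$. The function $\Div u_q=\Div\bar u_q+z_q\cdot\nabla\sigma_q$ is bounded, so $|\cD_{q+1}-\cD_q|\le C\delta$.

It remains to pass to the scales $(\lambda_{q+1},\Lambda_{q+1})$. Each letter of a word gains a factor at most $2/\eta$. For large $a$, an estimate $f=O(A)$ therefore gives $[f]_{q+1}\le CA$, and words of length $n\ge1$ are bounded by $n!^2A$. We also have
$$
\sup|u_{q+1}|\le\mathfrak M-\delta_q^{1/2}+C\delta_{q+1}^{1/2}\le\mathfrak M-\delta_{q+1}^{1/2}.
$$
Thus \eqref{eq:new-u} implies \eqref{ind:u} at stage $q+1$. Finally, Proposition~\ref{prop:Nash} and \eqref{eq:alpha} give
$$
\frac{[R_{q+1}]_{q+1}}{\eta_{q+1}^{-4}\delta_{q+2}}\le C\lambda_q^{-(b-1)(1-\beta(2b+1))+(5+4b)\alpha}\le C\lambda_q^{-7\alpha},
$$
and, in Case II,
$$
\frac{[\phi_{q+1}]_{q+1}}{\eta_{q+1}^{-1}\delta_{q+2}^{3/2}}\le C\lambda_q^{-(b-1)(1-\beta(3b+1))+(5+b)\alpha}\le C\lambda_q^{-13\alpha}.
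$$
This proves \eqref{ind:R} at stage $q+1$ for large $a$.

The only operations that are not local in time are solutions of transport equations on intervals of length $C\tau$. This proves the last assertion of the proposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
Let $\eta=\eta_0$ and $\Sigma=\sum_{k\ge1}\delta_k$. Consider the state $(0,S,0)$ with $S=\chi_*^2(\hat R_0-\Sigma\Id)$. Its velocity is $\bar u_0$, and
$$
\cM_0(0,S)=0,\qquad \cE_0(0,S)=-d\,\Sigma\chi_*^2.
$$
By \eqref{eq:data} and Lemma~\ref{lem:calculus}(c), the fields $\bar u_0,\nabla\bar u_0,\sigma_0,\hat R_0$ are $O(1)$ at scales $(\eta,\eta)$ along $\bar u_0$. Let $\Psi$ be transported by $\bar u_0$ and equal to the identity at a fixed time in $I$. By Lemma~\ref{lem:transport} with $\tau=1$, it is a chart on all of $I$.

For large $a$, the matrices $\check A=\nabla\Psi(\hat R_0-\Sigma\Id)\nabla\Psi^T$ lie in a fixed compact set of positive definite matrices. By Lemmas~\ref{lem:geometric} and~\ref{lem:pipes}, the amplitudes $a_i=\chi_*\sigma_0^{-1/2}\Gamma_i(\check A,0)$ give a Mikado representation of size one with this single chart.

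Apply Proposition~\ref{prop:Nash} with $\delta=1$, $\mu=\tau^{-1}=\eta$, and $\lambda=\lceil\Lambda_0/\eta\rceil$. Put $z_0=w$ and remove the negligible errors as in \eqref{eq:final}. Put $\phi_0=\phi'$ in Case II and $\phi_0=0$ in Case I. At scales $(\lambda,\lambda)$ along $u_0$ we obtain
$$
u_0=O(1),\qquad \nabla u_0=O(\Lambda_0/\eta),\qquad R_0,\ \phi_0=O(\eta^2/\Lambda_0).
$$
On passing to the scales $(\lambda_0,\Lambda_0)$, each letter again gains a factor at most $2/\eta$. This gives \eqref{ind:u} with $\mathfrak M$ independent of $a$. It also gives \eqref{ind:R}, because $1-\beta-k_*\beta b\ge20\alpha$ by \eqref{eq:alpha}.

In Case II, $\cD_0-\cD(\bar u_0,S,0)$ is negligible in size. By \eqref{eq:data}, $\cD(\bar u_0,S,0)\to\cD(\bar u,\bar R,0)$ uniformly on $J\times\T^d$ as $a\to\infty$.
\end{proof}

\appendix

\section{Gevrey estimates}

\begin{lem}\label{lem:calculus}
The following statements hold for any finite family of vector fields $Z_i$. They are pointwise: bounds assumed at one point give the conclusions at that point.
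\begin{enumerate}
\item[(a)] If $f=O(A)$ and $g=O(B)$, then $Z_if=O(A)$ and $fg=O(AB)$.
\item[(b)] If $F$ is Gevrey and $Z_ig=O(1)$ for every $i$, then $F(g)=O(1)$.
\item[(c)] Let $\hat Z_i=\sum_ja_{ij}Z_j+a_i$ be finitely many operators with coefficients $O(1)$, where the $a_i$ may be matrices. If $f=O(A)$, then $|\hat Z^nf|\le C^{n+1}n!^2A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $(n+1)!^2\le4^nn!^2$ and the Leibniz rule for words.

For (b), expand $Z^nF(g)$ as a sum over partitions of the $n$ letters into nonempty blocks. For $n\ge1$ this gives
$$
|Z^nF(g)|\le C^{n+1}\sum_{k=1}^n\ \sum_{\substack{n_1+\dots+n_k=n\\ n_j\ge1}}\frac{n!}{k!\,n_1!\cdots n_k!}\,k!^2\,n_1!^2\cdots n_k!^2.
$$
There are $2^{n-1}$ terms, and $k!\,n_1!\cdots n_k!\le n!$.

For (c), let $C\ge1$ be a constant in the hypotheses, and put $C_1=2C$. We prove by induction on $n$ that
$$
|Z^m\hat Z^nf|\le AC_1^{m+1}C_2^n(m+n)!^2\qquad\text{for all }m.
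$$
The case $n=0$ is the hypothesis. For $n\ge1$, expand the outermost operator $\hat Z_i$ and apply the Leibniz rule. If $\hat Z_i$ has at most $L$ terms, the result is bounded by
$$
LA\sum_{k=0}^m\binom mkC^{k+1}k!^2\,C_1^{m-k+2}C_2^{n-1}(m+n-k)!^2.
$$
Since $\binom mkk!^2(m+n-k)!^2\le(m+n)!^2$, the induction closes with $C_2=2LCC_1$.
\end{proof}

Rules (R1) and (R2) are special cases of (c). Rule (R3) follows from (b) with $g=L\,(t,x)$.

\begin{lem}\label{lem:transport}
Work at scales $(\lambda,\Lambda)$ along $u$, on a time interval of length at most $C\tau$, where $\tau\Lambda\ge1$. Suppose that $\nabla u,B=O(\tau^{-1})$ and $g=O(A/\tau)$. If
$$
D_tf=Bf+g,\qquad f(t_0,\cdot)=0,
$$
then $f=O(A)$. The same holds for two-scale fields. If $\nabla u=O(\nu/\tau)$ with $\nu\le1$, $D_t\Phi=0$, and $\Phi(t_0,\cdot)=\mathrm{id}$, then $(\nabla\Phi)^{\pm1}=\Id+O(\nu)$.
\end{lem}

\begin{proof}
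A fast variable $y$ can be treated as an additional spatial variable with zero velocity. Rescale so that $\tau=\lambda=A=1$ and $\Lambda\ge1$. For a spatial derivative $\partial^k$ of order $k$,
$$
D_t\partial^kf=\partial^k(Bf+g)-[\partial^k,u\cdot\nabla]f.
$$
Apply a word of length $n-k$ to the right-hand side. We obtain a word of length $n$ applied to $g$ and, for each $0\le i\le n$, at most $C\binom{n+1}{i+1}$ products. Each product consists of a word of length $i$ applied to $B$ or $\nabla u$ and a word of length $n-i$ applied to $f$.

Let $F_n(t)$ be the supremum of $|Z^nf|/n!^2$ at time $t$. Since $\binom{n+1}{i+1}i!^2(n-i)!^2\le(n+1)n!^2$,
\begin{equation}\label{eq:recursion}
\frac{|Z^{n-k}D_t\partial^kf|}{n!^2}\le C^{n+1}+C(n+1)\sum_{i=0}^nC^iF_{n-i}.
\end{equation}
When $k=n$, only spatial words occur on the right. Integration along trajectories, Gronwall's inequality, and induction on $n$ then give
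$$
|\partial^nf|\le n!^2(2C)^{n+1}e^{(2C+1)(n+1)|t-t_0|}.
$$
Every word of length $n+1$ which is not purely spatial has the form $Z^{n-k}Z_0\partial^k$. Hence \eqref{eq:recursion} and a second induction give $F_n\le C_1^{n+1}$ for a larger constant $C_1$.

For the last assertion, apply the result to $\nabla\Phi-\Id$ and $(\nabla\Phi)^{-1}-\Id$, using $D_t\nabla\Phi=-\nabla\Phi\,\nabla u$ and $D_t(\nabla\Phi)^{-1}=\nabla u\,(\nabla\Phi)^{-1}$.
\end{proof}

The next proof differentiates a kernel along pairs of trajectories, as in proofs of the analyticity of particle paths; see \cite{CVW15}.

\begin{lem}\label{lem:nonlocal}
Work at scales $(\lambda,\Lambda)$ along $u$, with $\nabla u=O(\Lambda)$. If $f=O(A)$, then $\cR f=O(A)$ and $\fint f\,dx=O(A)$.
\end{lem}

\begin{proof}
Write $\cR f(x)=\int_{\T^d}K(x-x')f(x')\,dx'$. The periodic Green functions of $\Delta$ and $\Delta^2$ are analytic away from the origin, and near it they differ from the Euclidean fundamental solutions by analytic functions. Thus
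$$
|\nabla^kK(h)|\le C^{k+1}k!\,|h|^{1-d-k},
$$
where $h$ is a shortest representative of $x-x'$.

Let $\tilde Z_i$ be the vector field $Z_i$ acting on $x$ and $x'$ simultaneously. Then $\tilde Z_ih=0$ for $i\ge1$, and
$$
\tilde Z^n\tilde Z_0h=\Lambda^{-1}\big((Z^nu)(x)-(Z^nu)(x')\big).
$$
For a scalar $g$ we have $\nabla Z_0g=(Z_0+\Lambda^{-1}(\nabla u)^T)\nabla g$. So Lemma~\ref{lem:calculus}(c) gives $|\nabla Z^nu|\le C^{n+1}n!^2\Lambda$. It follows that $\tilde Z_ih=O(|h|)$ at each point $(t,x,x')$. Parts (a) and (b) of that lemma, after rescaling by the value of $|h|$ at this point, give
$$
K(x-x')f(x')=O(A|h|^{1-d}).
$$
Under the integral sign, $Z_i$ acts as $\tilde Z_i$ for $i\ge1$, and $Z_0$ acts as $\tilde Z_0+\Lambda^{-1}\Div u(x')$. This is seen by changing variables along translations and along the flow, respectively. Part (c) and the integrability of $|h|^{1-d}$ prove the first bound. For the second, take $K$ constant.
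\end{proof}

\section{Tools for convex integration}

The following lemmas adapt the Mikado construction of \cite{DS17} to prescribed third moments, as in \cite{DK22}. The additional property that we need is the last one in Lemma~\ref{lem:pipes}.

\begin{lem}\label{lem:geometric}
Let $\mathcal K$ be a compact set of positive definite $l\times l$ matrices. There are finitely many pairs $(\xi_i,c_i)\in(\Z^l\setminus\{0\})\times\{0,\pm1\}$, with repetitions allowed, and Gevrey functions $\Gamma_i(A,\mathsf a)$ near $\mathcal K\times\{0\}$, such that
$$
\sum_i\Gamma_i^2\,\xi_i\otimes\xi_i=A,\qquad \sum_ic_i\Gamma_i^3\,\xi_i=\mathsf a\in\R^l.
$$
If $c_i\ne0$, then $\xi_i$ is one of the vectors $e_j$.
\end{lem}

\begin{proof}
Choose $c>0$ with $A-c\Id>0$ on $\mathcal K$. For each $j$, use the pairs $(e_j,\pm1)$ with coefficients determined by
$$
\Gamma_+^2+\Gamma_-^2=c,\qquad \Gamma_+^3-\Gamma_-^3=\mathsf a_j.
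$$
The implicit function theorem gives an analytic solution near $\Gamma_\pm=\sqrt{c/2}$.

It remains to represent $A-c\Id$ by pairs with $c_i=0$. Rational directions are dense, so every positive definite matrix lies in the interior of the cone generated by finitely many matrices $\xi\otimes\xi$ with $\xi\in\Z^l$. Near that matrix, the coefficients may be chosen affine and positive. Cover $\mathcal K-c\Id$ by finitely many such neighborhoods. Multiply the square roots of the coefficients by subordinate Gevrey cutoffs whose squares sum to one.
\end{proof}

\begin{lem}\label{lem:pipes}
Let $d\ge3$, and let $(\xi_i,c_i)\in(\Z^d\setminus\{0\})\times\{0,\pm1\}$ be a finite list. There are Gevrey functions $\psi_i$ on $\T^d$, with pairwise disjoint supports, such that
$$
\xi_i\cdot\nabla\psi_i=0,\qquad \langle\psi_i\rangle=0,\qquad \langle\psi_i^2\rangle=1,\qquad \langle\psi_i^3\rangle=c_i.
$$
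Moreover, if $i\ne i'$ and $\xi_i\cdot e_j=\xi_{i'}\cdot e_j=0$, then the supports of $\psi_i$ and $\psi_{i'}$ have disjoint projections to the $j$-th coordinate.
\end{lem}

\begin{proof}
For each $i$ take two closed geodesics with direction $\xi_i$. Since $d\ge3$, after generic translations all these geodesics are disjoint, and those orthogonal to $e_j$ lie in distinct hyperplanes $y_j=\text{const}$. Sufficiently thin tubes around them retain both separation properties.

In the first tube for the index $i$, choose a Gevrey function $\psi$ which is invariant along $\xi_i$ and satisfies $\langle\psi\rangle=0$, $\langle\psi^2\rangle=1$, and $\langle\psi^3\rangle>1$. Such a function is obtained by concentrating a mean-zero profile with positive third moment and normalizing it. Let $\psi'$ be its translate to the second tube. The function $\psi\cos\vartheta-\psi'\sin\vartheta$ has the same first two moments, and its third moment is $(\cos^3\vartheta-\sin^3\vartheta)\langle\psi^3\rangle$. This equals $c_i$ for some $\vartheta\in[0,\pi/2]$.
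\end{proof}

\begin{thebibliography}{99}

\bibitem{BDSV19} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{BMNV21} T. Buckmaster, N. Masmoudi, M. Novack, and V. Vicol, \emph{Intermittent convex integration for the 3D Euler equations}, Annals of Mathematics Studies 217, Princeton University Press, 2023.

\bibitem{CL22} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).

\bibitem{Chi14} E. Chiodaroli, \emph{A counterexample to well-posedness of entropy solutions to the compressible Euler system}, J. Hyperbolic Differ. Equ. 11 (2014).

\bibitem{CDK15} E. Chiodaroli, C. De Lellis, and O. Kreml, \emph{Global ill-posedness of the isentropic system of gas dynamics}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{CET94} P. Constantin, W. E, and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

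\bibitem{CVW15} P. Constantin, V. Vicol, and J. Wu, \emph{Analyticity of Lagrangian trajectories for well posed inviscid incompressible fluid models}, Adv. Math. 285 (2015).

\bibitem{DS17} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017).

\bibitem{DK22} C. De Lellis and H. Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022).

\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013).

\bibitem{FGSW17} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, and E. Wiedemann, \emph{Regularity and energy conservation for the compressible Euler equations}, Arch. Ration. Mech. Anal. 223 (2017).

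\bibitem{GS26} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.

\bibitem{GK22} V. Giri and H. Kwon, \emph{On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations}, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{GKN} V. Giri, H. Kwon, and M. Novack, \emph{The $L^3$-based strong Onsager theorem}, arXiv:2305.18509.

\bibitem{GR24} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).

\bibitem{Ise18} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).

\bibitem{Ise22} P. Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{Kal78} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).

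\bibitem{MQ26} S. Mao and P. Qu, \emph{An Onsager-type theorem for the compressible Euler equations}, arXiv:2610.41499.

\bibitem{Ons49} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento (9) 6, Supplemento (1949).

\end{thebibliography}

\end{document}
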